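\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Spacing distribution of quantized Anosov maps]
{Universality of the local spacing distribution for certain quantized Anosov maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a symplectic map of the $2D$-dimensional torus, composed of a
linear map and a kick by a potential $V$, and its quantization. According to
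the conjecture of Bohigas, Giannoni and Schmit, if the map is chaotic then the
spacing distribution of the eigenangles tends to that of GOE or GUE in the
semiclassical limit. We prove this, in probability, for a random potential which
does not depend on Planck's constant and has any prescribed finite smoothness,
provided $D$ is large in terms of the smoothness. In particular, there are
fixed Anosov diffeomorphisms whose quantizations have random matrix statistics
along a sequence of values of Planck's constant.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider a classical dynamical system together with its quantization, and let
Planck's constant tend to zero. Bohigas, Giannoni and Schmit, \cite{BGS},
conjectured that if the classical motion is chaotic, then on the scale of the
mean spacing the quantum spectrum looks like that of a large matrix from GOE
($\beta=1$) or GUE ($\beta=2$), according as the system has a time reversal
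symmetry or not. The limit should thus be the {\it sine process} of unit
density. We denote its correlation functions by $R_k^\beta$. They are
\begin{equation}
R_k^2(t_1,\dots,t_k)=\det\left(\frac{\sin\pi(t_i-t_j)}{\pi(t_i-t_j)}\right)_{i,j=1}^k
\end{equation}
for $\beta=2$, and are given by a Pfaffian for $\beta=1$, see \cite{Me}. We
write $p_\beta$ for the density of the distance between neighbouring points.

For random matrices this universality is now well understood. Johansson,
\cite{Jo}, proved it for hermitian Wigner matrices which contain a Gaussian
component. The Gaussian component was removed in \cite{ESY}, \cite{TV},
\cite{BEYY}, and its effect on general initial data was determined in
\cite{LSY}. Recent results cover band matrices, \cite{YY}, and random regular
graphs of fixed degree, \cite{HHW}, \cite{OA}, see also \cite{BH}. In these
models the ensemble changes with the size of the matrix, and there is no fixed
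classical system behind it. For a fixed system the evidence is numerical, or
comes from formal expansions in periodic orbits, \cite{Be}, \cite{SR},
\cite{MHBHA}. Averaging over perturbations was proposed as a route to a proof
in \cite{Zi}, and small random perturbations depending on Planck's constant
have been used to study wave functions, \cite{IV}. To our knowledge the
conjectured statistics have not been established for any fixed chaotic
classical system.

We establish them here for a standard family of examples, the perturbed cat
maps, in high dimension. Let $A$ be a symmetric integer $D\times D$ matrix with
even diagonal, let $B\in GL_D(\mathbb Z)$, and let $V$ be a real function on
$\mathbb T^D=\mathbb R^D/\mathbb Z^D$. The equations
\begin{equation}\label{map}
x'=(B^T)^{-1}p,\qquad p'=Ax'+\nabla V(x')-Bx
\end{equation}
define a symplectic map of $\mathbb T^{2D}$. If the linear map, $V=0$, is
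hyperbolic, for instance if $A$ is a large multiple of the identity, and if
$\|V\|_{C^2}$ is small, then (\ref{map}) is an Anosov diffeomorphism. Its
quantization with Planck's constant $1/N$ is the unitary matrix of size $M=N^D$
given by
\begin{equation}\label{quant}
U_N(x',x)=M^{-1/2}\exp\left(\frac{2\pi i}N\Big(\frac12x'\cdot Ax'-x'\cdot Bx\Big)
+2\pi iNV\Big(\frac{x'}N\Big)\right),
\end{equation}
where $x,x'\in\mathbb Z_N^D$. For $V=0$ the spectrum has arithmetic
degeneracies, \cite{HB}, so some genericity is necessary. For $V\ne0$ random
matrix statistics are seen numerically, \cite{BO}, \cite{KM}. We put $\beta=1$
if $B=B^T$, and $\beta=2$ otherwise.

Fix $s>2$, $\epsilon>0$ and an arbitrary $V_0\in C^2(\mathbb T^D)$, and let
\begin{equation}\label{pot}
V=V_0+\epsilon\sum_{l\in\mathbb Z^D}(1+|l|^2)^{-s/2-D/4}g_le_l ,
\end{equation}
where $e_l$ is the real Fourier basis and the $g_l$ are independent standard
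Gaussians. The series is almost surely in $C^k$ for all $k<s$. The potential is
drawn once, and the same $V$ is used for all $N$. Let $e^{i\vartheta_j}$,
$0\le\vartheta_1\le\dots\le\vartheta_M<2\pi$, be the eigenvalues of $U_N$.

\begin{theorem}\label{corr}
Assume that $D\ge1280s^2$. For every $k\ge1$ and every continuous $f$ on
$\mathbb R^k$ with compact support,
\begin{equation*}
\lim_{N\to\infty}\E\int_0^{2\pi}{\sum_{j_1,\dots,j_k}}'
f\Big(\frac{M(\vartheta_{j_1}-\alpha)}{2\pi},\dots,
\frac{M(\vartheta_{j_k}-\alpha)}{2\pi}\Big)\frac{d\alpha}{2\pi}
=\int_{\mathbb R^k}fR_k^\beta\,d^kt .
\end{equation*}
The sum is over distinct indices, and differences of angles are taken in
$(-\pi,\pi]$.
\end{theorem}

The spacings of a single matrix converge as well. With
$\vartheta_{M+1}=\vartheta_1+2\pi$, set
$S_N(u)=M^{-1}\#\{j\,;\,\vartheta_{j+1}-\vartheta_j\le2\pi u/M\}$.

\begin{theorem}\label{spac}
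Assume that $D\ge1280s^2$. For every $u\ge0$,
\begin{equation*}
\lim_{N\to\infty}\E\left|S_N(u)-\int_0^up_\beta(v)\,dv\right|=0 .
\end{equation*}
\end{theorem}

\begin{corollary}\label{cor}
For every $k\ge2$ and $\beta\in\{1,2\}$ there are a $C^k$ Anosov diffeomorphism
of the form (\ref{map}) and a sequence $N_j\to\infty$ such that
$S_{N_j}(u)\to\int_0^up_\beta$ for all $u\ge0$.
\end{corollary}

These results fall short of the full conjecture. The potential is random and
finitely smooth, and $D$ is large; we have not tried to optimize the constant.
The cases $D=1$ and $V\in C^\infty$ remain open. Moreover, the proof draws on
the high Fourier modes of $V$ and not on hyperbolicity, which is why $A$ and
$V_0$ are arbitrary. The theorems therefore also apply to coupled standard
maps, at a smoothness far below that required by KAM theory.

The starting point is the one of \cite{Jo}, to locate a Gaussian component and
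condition on the rest. Here the components are diagonal. There are large phases
on cells of side $N^{-1/2s}$, and independent phases of size $N^{1-s}$ at the
lattice points. In sect.\ 2 we show, by an argument of positive frequencies, that
the former make all entries of $U_N^T$ small up to times $T$ which are a power
of $M$, far beyond the Ehrenfest time. In sect.\ 3 and 4 we show that the latter,
when compressed to smaller and smaller spectral windows, acquire the covariance
of GOE or GUE. The descent through the scales by Gaussian increments is in the
spirit of \cite{SW}, \cite{YY}, the estimate of Schatten norms by Gaussian
interpolation is modelled on \cite{BBH}, and the ladder equation of sect.\ 3 is
of the type used in \cite{EKYY}. The passage to a hermitian matrix by a Cayley
transform goes back to \cite{FGP}. The theorems are deduced in sect.\ 5.

\section{The Gaussian components of the potential}

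We write $\tr=M^{-1}\Tr$. The operator norm is $\|\cdot\|$ and the Schatten
norms are $\|\cdot\|_r$. Diagonal matrices are identified with vectors, $\Pi$ is
the projection on the constant vector, and $\circ$ is the entrywise product, for
which $\|X\circ X'\|\le\|X\|\|X'\|$. Throughout, $Y$ is a diagonal matrix with
independent standard Gaussian entries, and $W$ is a GOE ($\beta=1$) or GUE
($\beta=2$) matrix with off-diagonal variance $1/M$. Constants may depend on
$A,B,D,s,\epsilon$.

The notation $X\prec y$ means that $\mathbb P(|X|>M^\varepsilon y)\le M^{-C}$
for all $\varepsilon,C>0$ and large $N$, and $O_\prec(y)$ is a number or a
matrix with norm $\prec y$. The quantities that we estimate in this way have
moments bounded by powers of $M$, so $\prec$ is preserved by conditional
expectation. They are Lipschitz in the spectral parameters with constants
polynomial in $M$, so the bounds hold simultaneously in these parameters. If $F$
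is a smooth scalar or matrix valued function of a standard Gaussian vector, then
\begin{equation}\label{conc}
\Big\|\sum_x\partial_xF\,\partial_xF^*\Big\|+
\Big\|\sum_x\partial_xF^*\partial_xF\Big\|\prec y^2
\quad\Longrightarrow\quad\|F-\E F\|\prec y .
\end{equation}
This follows from Pisier's inequality
$\E\|F-\E F\|^q\le(\pi/2)^q\,\E\|\sum_xg_x'\partial_xF\|^q$, where $g'$ is an
independent Gaussian vector, \cite{Pi}, and the norm bound for Gaussian matrix
series, \cite{Tr} ch.\ 4. Set
\begin{equation}\label{par}
\gamma=\frac1{4s},\qquad\eta_0=M^{-\gamma/10},\qquad t_0=\eta_0^{1/16}.
\end{equation}

\begin{lemma}\label{comp}
Let $f\in C_c^\infty(\mathbb R^D)$ and let $1\le L\le N$ be an integer. For
$b\in\mathbb Z_L^D$ let $f_b$ be the periodization of $f(Lx/N-b)$. There is
$c>0$ such that the covariance of $(2\pi NV(x/N))_{x\in\mathbb Z_N^D}$ dominates
twice that of $cNL^{-s}\sum_bg_bf_b$.
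\end{lemma}

\begin{proof}
By bounded overlap, $\|\sum c_bf(L\,\cdot-b)\|_{H^m(\mathbb T^D)}\le
CL^{m-D/2}|c|$ for integers $m\ge0$, and by H\"older's inequality for all
$m\ge0$. The Cameron--Martin space of $V$ is $H^{s+D/2}$. Take $m=s+D/2$ and
use duality.
\end{proof}

We use the lemma twice. First take $L=N$ and $f$ supported in the unit ball with
$f(0)=1$. This gives independent phases of variance $c^2N^{2-2s}$, which exceeds
$t_0=N^{-D/640s}$ when $D\ge1280s^2$ and $N$ is large. Then take
$L=\lfloor N^{1/2s}\rfloor$ and $f\ge0$ with $f\ge1$ on $[0,1]^D$. From now on
$f_b$ refers to this second choice, and $\sigma=cNL^{-s}\ge c\sqrt N$.

Let $\mathcal F_{xy}=M^{-1/2}e^{-2\pi ix\cdot By/N}$. Call a random unitary
matrix {\it admissible} if it has the form
\begin{equation}\label{adm}
U=e^{i\alpha}e^{i\varphi/2}\mathcal Fe^{i\varphi/2},\qquad
\varphi=\varphi_0+\sigma\sum_bg_bf_b+\sqrt\tau\,Y,\qquad\tau\asymp t_0,
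\end{equation}
where $\alpha$ is uniform on $[0,2\pi]$, $\varphi_0$ is any real diagonal random
matrix, and $\alpha,\varphi_0,g,Y$ are independent. After a conjugation and
multiplication by $e^{i\alpha}$, which do not affect the theorems, $U_N$ has the
law of an admissible matrix. If $\beta=1$ then $U=U^T$. If $\beta=2$ then
\begin{equation}\label{asym}
\|\mathcal F\circ\mathcal F^*\|^2=M^{-1}\#\{y\in\mathbb Z_N^D\,;\,(B-B^T)y=0\}\le C/N .
\end{equation}

\begin{lemma}\label{powers}
Let $U$ be as in (\ref{adm}), with any $\tau\ge0$. Then all entries of all
positive powers of $U$ satisfy $|(U^T)_{xy}|\prec\sqrt T\,M^{-\gamma}$.
\end{lemma}

\begin{proof}
Condition on everything except $\theta_b=\sigma g_b$. Up to a diagonal
conjugation, $U=e^{i\sum\theta_bf_b}S$ with $S$ unitary and $|S_{xy}|^2=1/M$.
The density of $\theta_b$ is $h_0^2$ with $h_0$ a Gaussian. Let $h$ be obtained
by restricting the Fourier transform of $h_0$ to $[-1/4,1/4]$ and normalizing in
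$L^2$. Replacing the law of $\theta$ by $\prod|h(\theta_b)|^2d\theta$ changes
probabilities by at most $CL^De^{-c\sigma^2}$, so we may do this.

Let $\chi_b$ be the projection on the cell $\{x\,;\,Lx/N\in b+[0,1)^D\}$, and
write $F=(U^T)_{xy}=\sum_bF_b$ with $F_b=(U^{T-1}\chi_bU)_{xy}$. Since
$\|\chi_bUe_y\|^2\le CL^{-D}$, Cauchy--Schwarz gives
\begin{equation*}
\sum_b|F_b|^2\le CL^{-D}\sum_b\|\chi_b(U^*)^{T-1}e_x\|^2\le CM^{-2\gamma}.
\end{equation*}
Expanding in paths $x_1,\dots,x_T$, we see that $F_b$ is a linear combination of
exponentials $e^{i\omega\cdot\theta}$ with $\omega_c=\sum_jf_c(x_j)$. Thus
\begin{equation*}
\omega_c\ge0\ \text{ for all }c,\qquad\omega_b\ge1,\qquad\sum_c\omega_c\le CT .
\end{equation*}
Consider a point in the support of the Fourier transform of
$F_{b_1}\cdots F_{b_k}\prod h(\theta_c)$. Its coordinates $b_1,\dots,b_k$ are at
least $3/4$, and at most $2CkT$ of its coordinates are that large. Hence no
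point lies in more than $(2CkT)^k$ of these supports. By Plancherel's formula
and Cauchy--Schwarz,
\begin{equation*}
\E|F|^{2k}\le(2CkT)^k\sum_{b_1,\dots,b_k}\E|F_{b_1}\cdots F_{b_k}|^2
\le(C'kTM^{-2\gamma})^k .
\end{equation*}
The lemma follows from Markov's inequality.
\end{proof}

\section{Spectral windows}

Let $U$ be admissible. Since its law is rotation invariant, it is enough to
study the spectrum near $1$. The hermitian matrix $H=-2i(U-1)(U+1)^{-1}$ has
eigenvalues $2\tan(\vartheta_j/2)$, it is real if $\beta=1$, and its resolvent is
\begin{equation}\label{res}
G(\zeta)=(H-\zeta)^{-1}=-\frac1{\zeta+2i}+\frac{i(1+z)^2}4(U-z)^{-1},\qquad
z=\frac{2+i\zeta}{2-i\zeta}.
\end{equation}
For a scale $0<\eta\le\eta_0$ put $n=M\eta$ and define the {\it window}
\begin{equation*}
w=\eta\,(1+|H-i\eta|^{-2})^{1/2},\qquad\eta\le w\le2 .
\end{equation*}
Summing over $y=2^j\eta\le1$ we have
\begin{equation}\label{dyad}
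w/\eta\le C\Big(1+\sum_y\im G(iy)\Big).
\end{equation}
Perturbations and resolvents will be rescaled, respectively, by
\begin{equation*}
\tilde X=\eta^{-1/2}w^{1/2}Xw^{1/2},\qquad\hat X=\eta\,w^{-1/2}Xw^{-1/2}.
\end{equation*}
Let $\cA$ map a diagonal matrix $f$ to $\tilde f$, and let $\pi_x=\cA e_x$,
which has rank one. The covariance of $\tilde Y$ and its mean field part are the
operators on Hilbert--Schmidt space given by
\begin{equation*}
\Phi(X)=\sum_x\pi_xX\pi_x=\cA\cA^*X,\qquad
\Phi_0(X)=\frac wn\Tr(wX)=\cA\Pi\cA^*X .
\end{equation*}
We identify this space with $\mathbb C^M\otimes\mathbb C^M$, so that
$\Phi=\sum\pi_x\otimes\bar\pi_x$, and set
\begin{equation*}
K_-=\Phi-\Phi_0,\qquad K_+=\sum_x\pi_x\otimes\pi_x .
\end{equation*}
These operators are nonnegative. Their nonzero eigenvalues are those of the Gram
matrices $\eta^{-1}(1-\Pi)(w\circ\bar w)(1-\Pi)$ and $\eta^{-1}w\circ w$, which
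increase with $w$.

To compare $Y$ with $W$ we remove scalars. Let
$\phi(X)=\Tr(w^2X)/\Tr w^2$ and $X^\circ=X-\phi(X)$. The rescaling
$\tilde X^\circ$ of $X^\circ$ is the orthogonal projection of $\tilde X$ on
$w^\perp$. With $U$ held fixed, define
\begin{gather*}
\Delta=\E[\tilde Y^\circ\otimes\tilde Y^\circ]-\E[\tilde W^\circ\otimes\tilde W^\circ],
\qquad\kappa=\|\Delta\|_2,\\
\Psi(X)=\E[\tilde Y^\circ X\tilde Y^\circ]-\E[\tilde W^\circ X\tilde W^\circ].
\end{gather*}
The matrix elements of $\Psi$ are those of $\Delta$, so $\|\Psi\|_2=\kappa$.

Fix $0<\nu\le\gamma/10$, put $\lambda=M^{-\nu/4}$, and fix an even integer
$r\ge32/\nu$. We only consider $M^{\nu-1}\le\eta\le\eta_0$, so that
\begin{equation}\label{sizes}
\eta\le\lambda^4,\qquad1/n\le\lambda^4,\qquad M^{1/r}\le\lambda^{-1/8}.
\end{equation}
We say that $U$ is {\it regular} at scale $\eta$ if
\begin{align}
&\|\diag(U-z)^{-1}\|_r\prec\lambda^{1/4}\quad\text{for }|z|\le1-\eta/3,\label{R1}\\
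&\|K_-\|_r\prec\lambda,\quad\text{and also }\|K_+\|_r\prec\lambda\text{ if }\beta=2.\label{R2}
\end{align}
The following is the central result. It will be proved at the end of sect.\ 4.

\begin{proposition}\label{main}
For every $0<\nu\le\gamma/10$, every admissible $U$ is regular at the scale
$\eta=M^{\nu-1}$, and at this scale $\kappa\prec M^{-\gamma/80}$.
\end{proposition}

It is essential that the bound on $\kappa$ does not depend on $\nu$. We first
collect some consequences of regularity.

\begin{lemma}\label{basic}
Let $U$ be regular at scale $\eta$.

(a) We have $w_{xx}\prec\eta$ and $(w^2)_{xx}=\frac\eta2(1+O_\prec(\lambda^{1/4}))$.
The norms $\|\cA\|$, $\|\Phi(1)\|$, $\|\Phi_0(1)\|$ are $\prec1$, and
$\Tr\Phi(1)\prec n$.

(b) We have $\|\sum c_x\pi_x\|\prec\sqrt\lambda$ for all unit vectors $c$, and
$\|\Psi\|\prec\lambda$.

(c) On the Schatten class $S_q$, the map $\Phi\otimes\id$ has norm $\prec1$ for
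$q\ge1$, and $K_-\otimes\id$ has norm $\prec\lambda^{2/q}$ for $q\ge2$.

(d) Let $Z=\sqrt{t_1}Y+\sqrt{t_2}W$ be independent of $U$, with
$t_1,t_2\le2\eta$, and let $R(\zeta)=(H+Z-\zeta)^{-1}$. Then
\begin{equation}\label{apriori}
\|\hat R(\zeta)\|\le\big\|\eta w^{-1/2}|R(\zeta)|w^{-1/2}\big\|
\prec1+\frac{\eta+|\re\zeta|}{|\im\zeta|}.
\end{equation}
\end{lemma}

\begin{proof}
The estimates on $w$ follow from (\ref{res}), (\ref{dyad}), (\ref{R1}) and
$w^2=\eta\im G(i\eta)+\eta^2$. The rest of (a) follows since
$\cA^*\cA=\eta^{-1}w\circ\bar w$ has row sums $\eta^{-1}(w^2)_{xx}$, and
$\Phi(1)=\eta^{-1}w^{1/2}\diag(w)w^{1/2}$.

For unit vectors $u,v$ we have $\sum_x|\langle u,\pi_xv\rangle|^2=
\langle uu^*,\Phi(vv^*)\rangle\prec\lambda+1/n$, which gives the first part of
(b). Next, $\E[\tilde WX\tilde W]=\Phi_0(X)$, plus $wX^Tw/n$ if $\beta=1$. The
centering subtracts from $\tilde Y$ and $\tilde W$ the matrix $w$ times a
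Gaussian scalar of variance $\prec1/n$. By Cauchy--Schwarz,
$\Psi=K_-+O_\prec(n^{-1/2})$, and (b) follows.

The maps $\Phi,\Phi_0$ are completely positive and self-adjoint, so their
tensor products with $\id$ have norm $\prec1$ on $S_\infty$ and $S_1$. On $S_2$
the norm of $K_-\otimes\id$ is $\|K_-\|$. Hence (c) follows by interpolation.

For (d) let $\eta_1=M^\varepsilon\eta$ with $\varepsilon$ small, and let
$Q=|G(i\eta_1)|\le w/\eta$. Since $Q_{xx}\prec1$ and $\|Q\|\le1/\eta_1$,
(\ref{conc}) gives $\|Q^{1/2}ZQ^{1/2}\|\prec M^{-\varepsilon/2}$. For
$y\ge\eta_1$ we have $|G(iy)|\le Q$, so by the Neumann series $R(iy)$ is of the
form $|G(iy)|^{1/2}X|G(iy)|^{1/2}$ with $\|X\|\le2$. Thus $\im R(iy)\le2Q$.
Summing as in (\ref{dyad}) we obtain
$|R(i\eta)|\le CM^\varepsilon(\log M)w/\eta$. Since $\varepsilon$ is arbitrary,
this is (\ref{apriori}) for $\zeta=i\eta$. The general case follows by the
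spectral theorem.
\end{proof}

\begin{lemma}\label{init}
Every admissible $U$ is regular at scale $\eta_0$, and there $\kappa\prec\sqrt M$.
\end{lemma}

\begin{proof}
Write $\eta=\eta_0$ and $\Lambda=\eta^{-3/2}M^{-\gamma}=\eta^{17/2}$. By lemma
\ref{powers} the entries of $(U-z)^{-1}=\sum_{T\ge1}z^{T-1}U^{-T}$ are
$\prec\Lambda$, which gives (\ref{R1}). This implies lemma \ref{basic}(a), and
hence $\kappa\le\sqrt M\|\cA\|^2+C\Tr w^2/n\prec\sqrt M$. It remains to prove
(\ref{R2}).

The norms of $K_\pm$ are invariant under diagonal conjugation. We can therefore
take $U=\xi S$, where $\xi=e^{i\sqrt\tau Y}$ and $S$ is (\ref{adm}) with
$\tau=0$. We condition on $S$. Let $a=\E\xi_x=e^{-\tau/2}$. For real $z=1-y$
with $\eta\le y\le t_0^4$ put
\begin{equation*}
\Gamma=(S^{-1}-z\xi)^{-1},\qquad\Gamma_0=(S^{-1}-za)^{-1}.
\end{equation*}
By lemma \ref{powers} their entries are $\prec\Lambda$. Also
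$\|\Gamma\|\le1/\eta$ and $\|\Gamma_0\|\le C/t_0$. Summing over dyadic $y$ in the
above range,
\begin{equation}\label{wbound}
w/\eta\le Ct_0^{-4}+C\sum_y\re(1+2z\xi\Gamma),
\end{equation}
because $1+2z\xi\Gamma=(1+zU)(1-zU)^{-1}$.

Let $\Gamma'$ be one of $\Gamma,\Gamma^T,\bar\Gamma,\Gamma^*$, taken at a second
point $z'$. It has the same form as $\Gamma$, with $\xi$ replaced by $\xi'=\xi$ in
the first two cases and by $\xi'=\bar\xi$ in the last two. Put
$J=\Gamma\circ\Gamma'$ and $J_0=\Gamma_0\circ\Gamma_0'$. We claim that
\begin{equation}\label{claim}
\begin{aligned}
&\|J\|\prec t_0^{-3}&&\text{for }\Gamma'=\Gamma,\ \Gamma^T,\text{ and for }
\Gamma'=\Gamma^*\text{ if }\beta=2,\\
&\|(1-\Pi)J\|\prec t_0^{-3}&&\text{for }\Gamma'=\bar\Gamma .
\end{aligned}
\end{equation}
Insert (\ref{wbound}) in the Gram matrices of $K_\pm$. The factors $\xi$ cancel
in $(\xi\Gamma)\circ\overline{(\xi\Gamma)}$ and do not affect the norms of the
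other terms. Hence (\ref{claim}) gives
$\|K_\pm\|\prec\eta t_0^{-8}=\eta^{1/2}\le\lambda^2$. As the ranks are at most
$M$, (\ref{R2}) follows.

To prove (\ref{claim}), note first that the derivative of $J$ with respect to
$Y_x$ is a bounded multiple of
$\diag(\Gamma_{\cdot x})\,\Gamma'\diag(\Gamma_{x\cdot})$, plus the same term with
$\Gamma$ and $\Gamma'$ interchanged. Bound one diagonal factor by $\Lambda$ and
sum the square of the other over $x$. Then (\ref{conc}) gives
\begin{equation}\label{Jconc}
\|J-\E J\|\prec\Lambda\eta^{-2}.
\end{equation}
Let $\Gamma^{(x)}$ be $\Gamma$ with $\xi_x$ replaced by $a$. It is independent of
$\xi_x$, and
$\Gamma=\Gamma^{(x)}+z(\xi_x-a)\Gamma^{(x)}e_xe_x^*\Gamma$. In particular the
$x$-th rows of $\Gamma$ and $\Gamma^{(x)}$ agree up to a scalar factor
$1+O_\prec(\Lambda)$, and so do the $x$-th columns. From
$\Gamma=\Gamma_0+z\Gamma_0(\xi-a)\Gamma$ we get
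$\|\E\Gamma-\Gamma_0\|\prec\Lambda\eta^{-2}$, and
\begin{equation*}
\E J_{uy}=(\Gamma_0)_{uy}\E\Gamma'_{uy}
+z\sum_x(\Gamma_0)_{ux}\E[(\xi_x-a)\Gamma_{xy}\Gamma'_{uy}].
\end{equation*}
Expanding first $\Gamma_{xy}$ and then $\Gamma'_{uy}$ in the variable $\xi_x$, we
find
\begin{equation*}
z\E[(\xi_x-a)\Gamma_{xy}\Gamma'_{uy}]=\mu\,\E[\Gamma'_{ux}J_{xy}]
+\E[d_x\Gamma_{xy}\Gamma'_{uy}]+\E[O_\prec(\Lambda)|\Gamma'_{ux}J_{xy}|],
\end{equation*}
where $\mu=zz'\E(\xi_x-a)(\xi'_x-a)$, and $d_x\prec\Lambda$ depends on $x$ only.
The second term contributes $\E(\Gamma_0d\,\Gamma)\circ\Gamma'$, and the third is
bounded by the Schur test. Both have norm $\prec\Lambda\eta^{-4}$. The first
contributes $\mu\E[(\Gamma_0\circ\Gamma')J]$, which we factor by (\ref{Jconc}).
This gives the ladder equation
\begin{equation}\label{ladder}
(1-\mu J_0)\,\E J=J_0+O_\prec(\eta^3).
\end{equation}

Since $\|J_0\|\le Ct_0^{-2}$, it remains to bound $1-\mu J_0$ from below.
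Replacing $z,z'$ by $1$ changes $\mu J_0$ by $O(t_0^2)$, so it is enough to do
this at $z=z'=1$. The identity
\begin{equation}\label{ward}
(1-zz'a^2)\Gamma_0(z)\Gamma_0(z')^*=1+za\Gamma_0(z)+z'a\Gamma_0(z')^*,
\end{equation}
in which the factors commute, shows that the matrix
$(1-a^2)|(\Gamma_0)_{xy}|^2$ then has row and column sums $1+O_\prec(\Lambda)$.
If $\xi'=\xi$, then $|\mu|=a^2(1-a^2)$, and the Schur test gives
$\|\mu J_0\|\le1-ct_0$. If $\xi'=\bar\xi$, then $\mu=1-a^2$ and
$\Gamma_0'=\overline{\Gamma_0^\sharp}$, where $\sharp$ is either the identity or
transposition. For a diagonal $f$ with $\|f\|_2=1$,
\begin{align*}
2\re\langle f,(1-\mu J_0)f\rangle
&=(1-a^2)\|\Gamma_0f-f\Gamma_0^\sharp\|_2^2+O_\prec(\Lambda)\\
&\ge ct_0\|f(S^\sharp)^{-1}-S^{-1}f\|_2^2+O_\prec(\Lambda),
\end{align*}
since $\|\Gamma_0^{-1}\|\le2$. If $\sharp$ is transposition and $\beta=2$, the
last squared norm is $2+o(1)$ by (\ref{asym}). If $\sharp$ is the identity, it
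equals $2$ when $\Pi f=0$, because $|S_{xy}|^2=1/M$. In this case (\ref{ward})
also shows that $\mu J_0$ commutes with $\Pi$ up to $O_\prec(\Lambda)$, for all
$z,z'$. So (\ref{claim}) follows from (\ref{ladder}) and (\ref{Jconc}).
\end{proof}

\section{Asymptotics}

We now pass from one scale to the next by adding a small part of the independent
phases.

\begin{proposition}\label{step}
There is $\delta=\delta(\nu)>0$ with the following property. Let $U$ be
admissible and regular at scale $\eta$, and let $\eta'=p\eta\ge M^{\nu-1}$ with
$M^{-\delta}\le p\le1$. Let $\Theta=\sqrt{2\eta}\,Y$ be independent of $U$, and
$U'=e^{i\Theta/2}Ue^{i\Theta/2}$. Then $U'$ is regular at scale $\eta'$. If
$\kappa\prec\kappa_0$ for a deterministic $\kappa_0\ge1/M$, then the
corresponding quantity for $U'$ at scale $\eta'$ satisfies
\begin{equation}\label{kappastep}
\kappa'\prec\min(\kappa_0,\ p\kappa_0+\lambda^{1/2}).
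\end{equation}
\end{proposition}

The proof is divided into five lemmas. In them $\E$ is the expectation over $Y$,
and $H',G',w'$ refer to $U'$ and $\eta'$. Hats and tildes always refer to $U$ and
$\eta$. The letter $P$ denotes a power $M^{C\delta}$, where $C$ depends only on
$r$ and may change from line to line. We choose $\delta$ so small that all the
finitely many such factors are at most $\lambda^{-1/2r}$. Put
\begin{equation*}
R(\zeta)=(H+\Theta-\zeta)^{-1},\qquad\cW=1+\sum_y\im\hat R(iy),
\end{equation*}
where the sum is over $y=2^j\eta'\le\eta$. By (\ref{apriori}),
\begin{equation}\label{Wbound}
\|\cW\|\prec1/p .
\end{equation}
We have $\partial_x\hat R=-\sqrt2\,\hat R\pi_x\hat R$. By lemma \ref{basic}(b),
differentiating in a unit direction therefore gains a factor $\sqrt\lambda$, at
the cost of a factor $P$.

\begin{lemma}\label{cayley}
For $\eta'/4\le y\le1$ we have $\|\hat G'(iy)-\hat R(iy)\|\prec P\sqrt\eta$. There
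is a matrix $\Xi$ with $\|\Xi\|\prec1$ such that, for all $X$,
\begin{equation}\label{newwindow}
\eta'^{-1/2}w'^{1/2}Xw'^{1/2}=p^{1/2}\,\Xi\cW^{1/2}\tilde X\cW^{1/2}\Xi^* .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf t=\tan(\Theta/2)$ and $\mathsf c=\cos(\Theta/2)$. The graph of $H$
consists of the pairs $(u+v,-2i(v-u))$ with $v=Uu$. Replacing $u,v$ by
$e^{-i\Theta/2}u$, $e^{i\Theta/2}v$ gives the graph of $H'$, and hence
\begin{equation}\label{moebius}
H'^{-1}=H_1^{-1}-\mathsf t/2,\qquad H_1=\mathsf c(H+2\mathsf t)\mathsf c .
\end{equation}
Let $G_1$ be the resolvent of $H_1$. At the point $iy$,
\begin{equation*}
G'-G_1=-\tfrac12(1+iyG')\,\mathsf t\,(1+iyG_1)=O_\prec(\sqrt\eta),
\end{equation*}
and we note that $\|\hat X\|\le\|X\|$ since $w\ge\eta$. Next,
$G_1=\mathsf c^{-1}(H+\Theta-iy+X)^{-1}\mathsf c^{-1}$ with
$\|X\|\prec\eta^{3/2}+\eta y$. The middle factor equals
$R+|R|^{1/2}O_\prec(\sqrt\eta/p)|R|^{1/2}$, and
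$w^{-1/2}\mathsf c^{-1}w^{1/2}=1+O_\prec(\sqrt\eta)$. Together with
(\ref{apriori}) this proves the first statement.

Now use (\ref{dyad}) for $w'$. The terms with $y\ge\eta$ have
$\|\hat G'(iy)\|\prec1$. Hence
$\Xi=(w'/p)^{1/2}w^{-1/2}\cW^{-1/2}$ has norm $\prec1$, and (\ref{newwindow})
holds.
\end{proof}

\begin{lemma}\label{onepoint}
For $|\re\zeta|\le\eta$ and $\eta'/4\le\im\zeta\le2\eta$,
\begin{equation}\label{one}
\|\diag R(\zeta)-i/2\|_r\prec\lambda^{1/4},\qquad
\E\hat R(\zeta)=\hat G(\zeta+i\eta)+O_\prec(P\lambda^{1/4}).
\end{equation}
Moreover $U'$ satisfies (\ref{R1}) at scale $\eta'$.
\end{lemma}

\begin{proof}
For a scalar $v$ with $\im v>0$, and $\omega=\zeta+2\eta v$, Gaussian
integration by parts gives
\begin{equation}\label{SD}
\E R=G(\omega)+2\eta\,G(\omega)\,\E[(\diag R-v)R].
\end{equation}
Since $|X_{xx}|\le\eta^{-1}w_{xx}\|\hat X\|\prec\|\hat X\|$, (\ref{conc}) shows
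that $R_{xx}-\E R_{xx}\prec P\sqrt\lambda$.

Take $v=\E\tr R$, and suppose for the moment that $\im\omega\ge\eta/2$ and
$|\omega|\prec\eta$. Then $\|\hat G(\omega)\|\prec1$, and
$\|\diag G(\omega)-i/2\|_r\prec\lambda^{1/4}$ by (\ref{R1}). Consider the map
$\mathcal Qf=2\eta\diag(G(\omega)fR)$ on diagonal matrices. Since
$\|Re_x\|^2=\im R_{xx}/\im\zeta$, and similarly for the rows of $G(\omega)$, its
norm on $\ell^\infty$ is $\prec P$. Furthermore
\begin{equation*}
\langle f',\mathcal Qf\rangle=2\Tr\big((\cA f')^*\hat G(\omega)(\cA f)\hat R\big),
\qquad\|\cA(1-\Pi)\|^2=\|K_-\|\prec\lambda .
\end{equation*}
Thus $\mathcal Q(1-\Pi)$ has norm $\prec P\sqrt\lambda$ on $\ell^2$, and by
interpolation $\prec P\lambda^{1/r}$ on $\ell^r$. Write
$\diag R-v=(1-\Pi)(\diag R-i/2)+(\tr R-v)$ and take the diagonal of (\ref{SD}).
For $\varrho=\E\|\diag R-i/2\|_r$ we obtain
\begin{equation*}
\varrho\prec\lambda^{1/4}+P\lambda^{1/r}\varrho+PM^{1/r}\sqrt\lambda .
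\end{equation*}
Hence $\varrho\prec\lambda^{1/4}$, and so $|v-i/2|\prec\lambda^{1/4}$.

The supposition on $\omega$ holds when $\im\zeta\ge\eta$, by (\ref{apriori}), and
it holds whenever $|v-i/2|\le1/4$. Since $v$ is continuous in $\zeta$, it holds
in the whole region. This proves the first bound in (\ref{one}). The second
follows from (\ref{SD}) with $v=i/2$.

By lemma \ref{cayley} and (\ref{res}), $U'$ satisfies the bound (\ref{R1}) at
$z=1-\eta'/3$. By rotation invariance of its law the bound holds on the circle
through this point, and by the maximum principle it holds inside.
\end{proof}

In particular $\|\E\cW\|\prec1$.

\begin{lemma}\label{Kstep}
The matrix $U'$ satisfies (\ref{R2}) at scale $\eta'$.
\end{lemma}

\begin{proof}
Let $Z=K_-$, or $Z=K_+$ if $\beta=2$, and let $Z'$ be the corresponding operator
for $U'$. Apply (\ref{newwindow}) in both tensor factors, and bound the two
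factors $\cW^{1/2}$ acting on the second one by (\ref{Wbound}). This gives
\begin{equation*}
\|Z'\|_r\prec\|(\cW\otimes1)^{1/2}Z(\cW\otimes1)^{1/2}\|_r=F^{1/r},\qquad
F=\Tr\big((\cW\otimes1)Z\big)^r .
\end{equation*}
By (\ref{conc}), $F-\E F\prec P\sqrt\lambda\,\lambda^r$. It is therefore enough
to show that $\E F\prec\lambda^r$.

In the $j$-th copy of $\cW$ replace $Y$ by $\sqrt\rho\,Y+\sqrt{1-\rho}\,Y_j$,
with independent $Y_j$. At $\rho=0$ the expectation is at most
$\|\E\cW\|^r\|Z\|_r^r\prec\lambda^r$. By Gaussian integration by parts, its
derivative in $\rho$ is a sum of terms in which $\partial_x$ acts on two
different copies, summed over $x$. So it is a sum of $O(\log^2M)$ expectations of
\begin{equation}\label{chord}
\Tr\big[(\Phi\otimes\id)(Q)\,Q'\big].
\end{equation}
Here $Q$ and $Q'$ are products of $\ell$ and $r-\ell$ factors $Z$, separated and
bordered by matrices $X\otimes1$ with $\|X\|\prec P$. As $\Phi$ is self-adjoint,
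we may assume that $1\le\ell\le r/2$.

Write $Q=Q_1Q_2$ with $Q_1=(X\otimes1)Z$. Then $(\Phi\otimes\id)(Q)$ is the row
$((\pi_x\otimes1)Q_1)_x$ times the column $(Q_2(\pi_x\otimes1))_x$. By H\"older's
inequality and lemma \ref{basic}(c), (\ref{chord}) is
\begin{equation*}
\prec P\lambda^{r-1}\,\|(\Phi\otimes\id)(Q_1Q_1^*)\|_{r/2}^{1/2}.
\end{equation*}
Split $\Phi=K_-+\Phi_0$. The contribution of $K_-$ to the last norm is
$\prec P\lambda^{4/r}\lambda^2$, by lemma \ref{basic}(c). With $\Tr_1$ the partial
trace over the first factor,
\begin{equation*}
0\le(\Phi_0\otimes\id)(Q_1Q_1^*)\le2\|X\|^2\,w\otimes n^{-1}\Tr_1Z^2 .
\end{equation*}
Now $\Tr_1K_+^2=\sum_{x,y}\Tr(\pi_x\pi_y)\pi_x\pi_y\le\|\cA\|^2\Phi(1)$, which
has norm $\prec1$. The same holds for $K_-$, since $K_-^2\le\|K_-\|\Phi$ and
$\Tr_1\Phi=\sum_x(\Tr\pi_x)\bar\pi_x$ is not needed: it suffices to use
$K_-^2\le2\Phi^2+2\Phi_0^2$, the bound just obtained, which applies equally to
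$\Phi^2$, and $\Tr_1\Phi_0^2=n^{-2}(\Tr w^2)\bar w^2$. So the contribution of
$\Phi_0$ is $\prec PM^{4/r}/n\le P\lambda^3$. Hence (\ref{chord}) is
$\prec P\lambda^{2/r}\lambda^r$, and the lemma follows.
\end{proof}

Let $\cU$ be the positive operator $X\mapsto\cW X\cW$ on Hilbert--Schmidt space.

\begin{lemma}\label{twopoint}
If $\Tr(wX)=0$, then $\langle X,(\E\,\cU)X\rangle\prec\|X\|_2^2$, uniformly in $X$.
\end{lemma}

\begin{proof}
Let $\zeta_j=\pm iy_j$ with $\eta'\le y_j\le\eta$, $j=1,2$. With the same signs,
put $m_j=\pm i/2$, $R_j=R(\zeta_j)$ and $G_j=G(\zeta_j\pm i\eta)$. For any $X$,
integration by parts gives
\begin{equation*}
\E[\hat R_1X\hat R_2]=\hat G_1X\,\E\hat R_2+2\hat G_1\,\E\big[(\Phi(\hat R_1)-m_1w)
\hat R_1X\hat R_2+\Phi(\hat R_1X\hat R_2)\hat R_2\big].
\end{equation*}
Here $\Phi(\hat R_1)-m_1w=w^{1/2}(\diag R_1-m_1)w^{1/2}=O_\prec(\lambda^{1/4})$. In
the last term, $K_-$ contributes $\prec P\lambda\|X\|_2$ in Hilbert--Schmidt norm,
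and
\begin{equation*}
\Phi_0(\hat R_1X\hat R_2)=h(X)w,\qquad h(X)=n^{-1}\Tr(X\hat R_2w\hat R_1).
\end{equation*}
Since $\|w\|_2\prec\sqrt n$, the Gaussian Poincar\'e inequality bounds the
standard deviation of $h(X)$ by $\prec P\sqrt{\lambda/n}\,\|X\|_2$. Using
(\ref{one}) we conclude that
\begin{equation}\label{two}
\big\|\E[\hat R_1X\hat R_2]-\hat G_1X\hat G_2-2\,\E h(X)\,\hat G_1w\hat G_2\big\|_2
\prec P\lambda^{1/4}\|X\|_2 .
\end{equation}
It remains to show that $\sqrt n\,|\E h(X)|\prec\|X\|_2$ when $\Tr(wX)=0$. Apply
(\ref{two}) to the matrix $w$, with the indices interchanged. This gives
\begin{equation*}
\sqrt n\,|\E h(X)|\prec(1+|\E h(w)|)\,n^{-1/2}|\Tr(X\hat G_1w\hat G_2)|
+P\lambda^{1/4}\|X\|_2 .
\end{equation*}
Now $h(w)=\eta\tr R_1R_2$ is $\eta$ times a divided difference of $\tr R$. If the
two signs agree, then $h(w)\prec P\lambda^{1/4}\le1$ by (\ref{one}) and Cauchy's
estimate, and we are done. If they differ, then $h(w)\prec\eta/(y_1+y_2)$. In
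this case, since $\eta^2|H-i\eta|^{-2}=w^2-\eta^2$, the spectral theorem gives
\begin{equation*}
\|\hat G_1w\hat G_2-w\|_2\le C\frac{y_1+y_2}\eta\|w\|_2+C\eta\sqrt M
\prec\frac{y_1+y_2}\eta\sqrt n .
\end{equation*}
As $\Tr(wX)=0$, the required bound follows.

Thus $\|\E[\hat R_1X\hat R_2]\|_2\prec\|X\|_2$. Sum over the terms of $\cW$,
using $\|\E\cW\|\prec1$ for the products which contain the constant term.
\end{proof}

\begin{lemma}\label{kstep}
The estimate (\ref{kappastep}) holds.
\end{lemma}

\begin{proof}
Regard $\Delta$ as a vector in $w^\perp\otimes w^\perp$. The map
$\tilde X\mapsto\eta'^{-1/2}w'^{1/2}Xw'^{1/2}$ sends $w$ to a multiple of $w'$, and
the new centering is the orthogonal projection on $w'^\perp$. Hence, by
(\ref{newwindow}),
\begin{equation*}
\kappa'^2\prec p^2F,\qquad F=\langle\Delta,(\cU\otimes\cU)\Delta\rangle .
\end{equation*}
By (\ref{conc}), $F$ and $F_1=\langle\Delta,(\cU\otimes1)\Delta\rangle$ differ
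from their expectations by $\prec P\sqrt\lambda\,\kappa_0^2$. By (\ref{Wbound})
we have $F\prec p^{-2}F_1$, and by lemma \ref{twopoint} we have
$\E F_1\prec\kappa_0^2$. This gives $\kappa'\prec\kappa_0$.

For the other bound, interpolate as in lemma \ref{Kstep} between equal and
independent Gaussians in the two copies of $\cU$. At the independent end we have
$\langle\Delta,(\E\,\cU\otimes\E\,\cU)\Delta\rangle\prec\kappa_0^2$, by lemma
\ref{twopoint}. The derivative is a sum of $O(\log^2M)$ expectations of terms
$\langle\Delta_1,\mathcal T\Delta_2\rangle$. Here $\Delta_1,\Delta_2$ are obtained
from $\Delta$ by applying a matrix of norm $\prec P$ to each of its four indices.
The operator $\mathcal T$ acts on one index of each tensor factor, and it is
$\Phi$ or $K_+$, up to complex conjugation.

If $\beta=2$ then $\|K_+\|\prec\lambda$, and if $\beta=1$ then $K_+=\Phi$. So
$\mathcal T=O_\prec(\lambda)$ or $\mathcal T=\Phi_0+O_\prec(\lambda)$. The part of
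norm $\prec\lambda$ contributes $\prec P\lambda\kappa_0^2$. In the cases where
$\Phi_0$ occurs, view $\Delta$ as an operator from the two remaining indices to
the two on which $\mathcal T$ acts. This operator is $\Psi$, up to transposition.
Since $\Phi_0$ has rank one and norm $\prec1$, it contributes
$\prec P\|\Psi\|^2\prec P\lambda^2$. Thus $F\prec\kappa_0^2+P\lambda^2$, and
$\kappa'\prec p\kappa_0+\lambda^{1/2}$.
\end{proof}

This proves proposition \ref{step}.

\begin{proof}[Proof of proposition \ref{main}]
Choose scales $\eta_0>\eta_1>\dots>\eta_J=M^{\nu-1}$ with
$\eta_{j+1}\ge M^{-\delta}\eta_j$ and $J$ bounded, such that $M^{\gamma/10-1}$ is
one of them. Let $U_0$ be as in (\ref{adm}), with $\tau$ replaced by
$\tau-2\sum_{j<J}\eta_j\asymp t_0$. Obtain $U_{j+1}$ from $U_j$ as in proposition
\ref{step}. All the $U_j$ are admissible, and $U_J$ has the law of $U$. By lemma
\ref{init} and induction, $U_j$ is regular at scale $\eta_j$.

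If $\nu=\gamma/10$, the second bound in (\ref{kappastep}) gives
\begin{equation*}
\kappa\prec\sqrt M\,\eta_J/\eta_0+\lambda^{1/2}\prec M^{-\gamma/80}.
\end{equation*}
If $\nu$ is smaller, apply this case to the admissible matrix $U_j$ with
$\eta_j=M^{\gamma/10-1}$. The first bound in (\ref{kappastep}) then preserves the
estimate in the remaining steps.
\end{proof}

\section{Proof of the theorems}

We need the following result, \cite{LSY} theorem 2.2. It is stated there for
$\beta=1$, and the remark which follows it covers $\beta=2$. Let $H$ be a
deterministic hermitian matrix, real if $\beta=1$, with $\|H\|\le M^C$. Suppose
that
\begin{equation}\label{LSYreg}
c\le\im\tr(H-E-iy)^{-1}\le C\qquad\text{for }|E|\le E_*,\ y_*\le y\le10,
\end{equation}
where $y_*\ge M^{\varepsilon-1}$, $E_*\le M^{-\varepsilon}$ and
$M^\varepsilon y_*\le t\le M^{-\varepsilon}E_*^2$ for some $\varepsilon>0$. Let
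$v(\zeta)$ be the solution of $v=\tr(H-\zeta-tv)^{-1}$ with $\im v>0$. Then the
correlation functions of $H+\sqrt tW$ at $0$, rescaled by the density
$M\im v(i0)/\pi$, converge to $R^\beta_k$ when tested against smooth functions of
compact support.

\begin{proof}[Proof of theorem \ref{corr}]
By inclusion and exclusion, and by approximation of the test function, it is
enough to find the limits of the moments
\begin{equation}\label{mom}
\E\prod_{j=1}^k\Tr f_j(MH),\qquad f_j\in C_c^\infty(\mathbb R),
\end{equation}
for an admissible matrix with Cayley transform $H$. Put
\begin{equation*}
\nu=\frac\gamma{480},\quad\eta=M^{\nu-1},\quad n=M^\nu,\quad\theta=M^{-\nu/16},
\quad t=M^{\nu'-1},\quad\nu'=\frac\nu{32(k+2)},
\end{equation*}
and let $n'=Mt$. Our matrix has the law of $e^{i\Theta/2}Ue^{i\Theta/2}$, where
$U$ is admissible and $\Theta=\sqrt t\,(Y-\tr Y)$. The scalar $\tr Y$ is absorbed
by the uniform phase of $U$. From now on $H$ belongs to $U$. By proposition
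\ref{main}, $U$ is regular at the scales $\eta$, $t$ and $y_*=M^{\nu'/2-1}$, each
with its own parameters. We use the window at scale $\eta$, where
$\lambda^{1/4}=\theta$ and $n^3\kappa\prec\theta$. Consider
\begin{equation*}
H_\rho=H+\sqrt{\rho t}\,Y^\circ+\sqrt{(1-\rho)t}\,W^\circ,\qquad0\le\rho\le1 .
\end{equation*}
By lemma \ref{basic}(a), $\phi(Y)-\tr Y\prec\theta M^{-1/2}$ and
$\phi(W)\prec(Mn)^{-1/2}$. In particular the centering shifts $H_\rho$ by
$\prec t$. Let $R=(H_\rho-\zeta/M)^{-1}$ with $\zeta$ bounded. Lemma
\ref{basic}(d), at the scales $t$ and $\eta$, gives
\begin{equation}\label{micro}
\tr|R|\prec n'/|\im\zeta|,\qquad\|\hat R\|\prec n/|\im\zeta| .
\end{equation}
Thus $H_\rho$ has $\prec n'$ eigenvalues in $[-C/M,C/M]$. Moving these
eigenvalues by $\prec\sqrt{n'}\theta/M$ changes (\ref{mom}) by $o(1)$.

By (\ref{moebius}) and the min-max principle, the eigenvalues of size $O(1/M)$ of
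the Cayley transform of $e^{i\Theta/2}Ue^{i\Theta/2}$ agree with those of
$H+2\mathsf t$ up to $\prec t/M$. They therefore agree with those of $H+\Theta$ up
to $\prec t^{3/2}$. The matrices $H+\Theta$ and $H+\sqrt tW$ differ from $H_\rho$
at $\rho=1$ and $\rho=0$, respectively, by scalars $\prec\sqrt{n'}\theta/M$. So it
suffices to show that (\ref{mom}), evaluated at $H_\rho$, has derivative $o(1)$ in
$\rho$, and to find its limit for $H+\sqrt tW$.

By the Helffer--Sj\"ostrand formula, $\Tr f_j(MH_\rho)$ is an integral of $\tr R$
over bounded $\zeta$, with a weight vanishing to any order on the real axis. We
may therefore consider $\E\prod_j\tr R_j$, and omit fixed powers of
$1/|\im\zeta_j|$ from the bounds. The derivative in $\rho$ is a sum of terms
\begin{equation*}
t\,(\E_Y-\E_W)\tr(R_i^2X^\circ)\tr(R_j^2X^\circ)
\quad\text{and}\quad
t\,(\E_Y-\E_W)\tr(R_j^2X^\circ R_jX^\circ),
\end{equation*}
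multiplied by at most $k$ factors $\tr R_l$. Here $\E_Y$ and $\E_W$ average over
an independent copy $X$ of $Y$ and of $W$, respectively.

We have $\tr(R^2X^\circ)=M^{-1}\eta^{-3/2}\Tr(\hat Rw\hat R\tilde X^\circ)$, and
$\|\hat Rw\hat R\|_2\prec n^{5/2}$. Hence the terms of the first kind are
$\prec n^3\kappa$. In a term of the second kind, write the last resolvent as
$R=G_0+(R-G_0)$ with $G_0=G(i\eta)$. Since $\|\tilde Y^\circ\|_2$,
$\|\tilde W^\circ\|_2$ and $\|w\|_2$ are $\prec\sqrt n$, the resolvent identity
gives $\|\hat R-\hat G_0\|_2\prec n^{3/2}$. So the contribution of $R-G_0$ is
\begin{equation*}
\frac t{M\eta^2}\Tr\big(\hat Rw\hat R\,\Psi(\hat R-\hat G_0)\big)\prec n^3\kappa .
\end{equation*}
Finally, $\E[\phi(X)X]$ and $\E\phi(X)^2$ are $O_\prec(1/M)$ for both choices of
$X$, so
\begin{equation*}
(\E_Y-\E_W)X^\circ G_0X^\circ=\diag G_0-\tr G_0+O_\prec(\|G_0\|/M)=O_\prec(\theta).
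\end{equation*}
The contribution of $G_0$ is thus $\prec t\theta\tr|R|^2\prec n'^2\theta$.
Altogether the derivative is $\prec n'^{\,k+2}\theta=M^{-\nu/32}$.

It remains to treat $H+\sqrt tW$, conditionally on $H$. By (\ref{res}) and
(\ref{R1}) at scale $y_*$, condition (\ref{LSYreg}) holds with $E_*=M^{-1/4}$,
outside an event whose probability is smaller than any power of $M$. By rotation
invariance, $\|H\|\le M^{k+2}$ outside an event of probability $O(M^{-k-1})$.
These events are negligible, since the product in (\ref{mom}) is $O(M^k)$. For
$|\zeta|\le t$ the map $v\mapsto\tr G(\zeta+tv)$ sends the disc $|v-i/2|\le1/4$
into an $o(1)$-neighbourhood of $i/2$. Hence $v(i0)=i/2+o(1)$, and the density is
$(1+o(1))M/2\pi$. The theorem now follows from the result of \cite{LSY} quoted
above.
\end{proof}

\begin{proof}[Proof of theorem \ref{spac}]
Let $\alpha$ be uniform, and consider the points
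$M(\vartheta_j-\alpha)/2\pi$. The sine process is determined by its correlation
functions. By theorem \ref{corr} our points therefore converge to it in
distribution, and the numbers of points in bounded intervals have bounded
moments. For a configuration of points, let $X_\ell$ be $1/\ell$ times the number
of points in $[0,\ell)$ whose right neighbour is within distance $u$. The average
of $X_\ell$ over $\alpha$ is exactly $S_N(u)$, and $X_\ell$ is almost surely
continuous at the sine process. With $c=\int_0^up_\beta$, Jensen's inequality
gives
\begin{equation*}
\limsup_{N\to\infty}\E|S_N(u)-c|\le\lim_{N\to\infty}\E|X_\ell-c|
=\E_{\rm sine}|X_\ell-c| .
\end{equation*}
By the formulas in \cite{Me}, the correlation functions of the sine process
factorize at large separation, so the process is ergodic. Since
$\E_{\rm sine}X_\ell=c$, the right hand side tends to $0$ as $\ell\to\infty$.
\end{proof}

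\begin{proof}[Proof of corollary \ref{cor}]
Take $s=k+2$, $D\ge1280s^2$ and $V_0=0$. Choose $B$ symmetric or not, according
to $\beta$, and let $A$ be a large even multiple of the identity, so that the
linear map is hyperbolic. The Anosov property is open in the $C^1$ topology, and
$\|V\|_{C^2}$ is arbitrarily small with positive probability. Hence (\ref{map}) is
a $C^k$ Anosov diffeomorphism with positive probability. By theorem \ref{spac} and
a diagonal argument there is a sequence $N_j$ along which, almost surely,
$S_{N_j}(u)$ converges for all rational $u$. By monotonicity it then converges for
all $u$.
\end{proof}

\begin{thebibliography}{MHBHA}

\bibitem[BBH]{BBH} A. S. Bandeira, M. T. Boedihardjo, R. van Handel, {\em Matrix
concentration inequalities and free probability,} Invent. Math., {\bf 234} (2023),
419--487

\bibitem[BO]{BO} M. Bas\'ilio de Matos, A. M. Ozorio de Almeida, {\em Quantization
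of Anosov maps,} Ann. Phys., {\bf 237} (1995), 46--65

\bibitem[Be]{Be} M. V. Berry, {\em Semiclassical theory of spectral rigidity,}
Proc. Roy. Soc. London A, {\bf 400} (1985), 229--251

\bibitem[BGS]{BGS} O. Bohigas, M.-J. Giannoni, C. Schmit, {\em Characterization of
chaotic quantum spectra and universality of level fluctuation laws,} Phys. Rev.
Lett., {\bf 52} (1984), 1--4

\bibitem[BEYY]{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau, J. Yin, {\em Fixed energy
universality for generalized Wigner matrices,} Comm. Pure Appl. Math., {\bf 69}
(2016), 1815--1881

\bibitem[BH]{BH} P. Bourgade, J. Huang, {\em Loop equations characterize random
matrix statistics,} arXiv:2607.07617

\bibitem[EKYY]{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau, J. Yin, {\em Delocalization
and diffusion profile for random band matrices,} Commun. Math. Phys., {\bf 323}
(2013), 367--416

\bibitem[ESY]{ESY} L. Erd\H os, B. Schlein, H.-T. Yau, {\em Universality of random
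matrices and local relaxation flow,} Invent. Math., {\bf 185} (2011), 75--119

\bibitem[FGP]{FGP} S. Fishman, D. R. Grempel, R. E. Prange, {\em Chaos, quantum
recurrences, and Anderson localization,} Phys. Rev. Lett., {\bf 49} (1982),
509--512

\bibitem[HB]{HB} J. H. Hannay, M. V. Berry, {\em Quantization of linear maps on a
torus: Fresnel diffraction by a periodic grating,} Physica D, {\bf 1} (1980),
267--290

\bibitem[HHW]{HHW} Y. He, J. Huang, X. Wang, {\em Bulk universality of random
regular graphs,} arXiv:2610.08127

\bibitem[IV]{IV} M. Ingremeau, M. Vogel, {\em Emergence of Gaussian fields in noisy
quantum chaotic dynamics,} preprint (2023)

\bibitem[Jo]{Jo} K. Johansson, {\em Universality of the local spacing distribution
in certain ensembles of Hermitian Wigner matrices,} Commun. Math. Phys., {\bf 215}
(2001), 683--705

\bibitem[KM]{KM} J. P. Keating, F. Mezzadri, {\em Pseudo-symmetries of Anosov maps
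and spectral statistics,} Nonlinearity, {\bf 13} (2000), 747--775

\bibitem[LSY]{LSY} B. Landon, P. Sosoe, H.-T. Yau, {\em Fixed energy universality of
Dyson Brownian motion,} Adv. Math., {\bf 346} (2019), 1137--1332

\bibitem[Me]{Me} M. L. Mehta, {\em Random Matrices,} 2nd ed., Academic Press, San
Diego 1991

\bibitem[MHBHA]{MHBHA} S. M\"uller, S. Heusler, P. Braun, F. Haake, A. Altland, {\em
Semiclassical foundation of universality in quantum chaos,} Phys. Rev. Lett.,
{\bf 93} (2004), 014103

\bibitem[OA]{OA} OpenAI, {\em GOE bulk universality for fixed-degree random regular
graphs,} preprint (2026), github.com/openai/math

\bibitem[Pi]{Pi} G. Pisier, {\em Probabilistic methods in the geometry of Banach
spaces,} in Probability and Analysis, Lecture Notes in Math. 1206, Springer 1986

\bibitem[SR]{SR} M. Sieber, K. Richter, {\em Correlations between periodic orbits
and their r\^ole in spectral statistics,} Phys. Scripta, {\bf T90} (2001), 128--133

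\bibitem[SW]{SW} P. von Soosten, S. Warzel, {\em Non-ergodic delocalization in the
Rosenzweig--Porter model,} Lett. Math. Phys., {\bf 109} (2019), 905--922

\bibitem[TV]{TV} T. Tao, V. Vu, {\em Random matrices: universality of local
eigenvalue statistics,} Acta Math., {\bf 206} (2011), 127--204

\bibitem[Tr]{Tr} J. A. Tropp, {\em An introduction to matrix concentration
inequalities,} Found. Trends Mach. Learn., {\bf 8} (2015), 1--230

\bibitem[YY]{YY} H.-T. Yau, J. Yin, {\em Delocalization of one-dimensional random
band matrices,} arXiv:2501.01718

\bibitem[Zi]{Zi} M. R. Zirnbauer, {\em Pair correlations of quantum chaotic maps
from supersymmetry,} in Supersymmetry and Trace Formulae, Kluwer/Plenum 1999

\end{thebibliography}
\end{document}
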